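\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\tv}{\mathbf{t}}
\newcommand{\Zl}{\overline{\Z}_\ell}
\newcommand{\Ql}{\overline{\Q}_\ell}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\newcommand{\seg}[2]{\par\bigskip\noindent\textbf{(#1) #2.}\par\nobreak\smallskip\noindent\ignorespaces}
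\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{proof}{\par\noindent\emph{Proof.}\ }{\hfill$\Box$\par\medskip}

\begin{document}

\title{The supersingular locus and the first homology of compact Shimura varieties of $\mathrm{U}(1,n-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textsc{Abstract.}
Let $\Gamma$ be a cocompact congruence lattice in $\SU(1,n-1)$, $n\ge5$, defined by a hermitian form over a CM field. We show that every prime dividing the order of the torsion of $H_1(\Gamma,\Z)$ divides an explicit integer, which depends only on $n$, the field, and the set of bad primes. For all other primes $\ell$, theta series account for the whole of $H^1(\Gamma,\F_\ell)$. Restriction to the Fermat curves in the supersingular locus at an inert prime turns a cohomology class into an automorphic form mod $\ell$ on a definite unitary group. We identify this form by expanding it in toric periods, which take the place of Fourier coefficients.

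\section*{Introduction}

Let $F\neq\Q$ be a totally real field and let $E$ be a totally imaginary quadratic extension of $F$. Let $V$ be a hermitian space over $E$ of dimension $n$, of signature $(n-1,1)$ at one real place and positive definite at the others. For a neat compact open subgroup $K$ of the finite adelic points of $\mathrm{U}(V)$ there is a smooth projective Shimura variety $X_K$ over $E$. Its components are quotients of the complex ball of dimension $n-1$ by congruence subgroups $\Gamma\subset\SU(V)(F)$.

The group $H^1(X_K,\C)$ is spanned by theta lifts from $\mathrm{U}(1)$. This is due to Gelbart and Rogawski \cite{GR} for $n=3$; for general $n$ see \cite{BMM} and \cite{Liu}. The proofs use the trace formula or poles of $L$-functions, and they say nothing about torsion. In this paper we prove the corresponding result with integral coefficients.

Fix a finite set $S$ of prime numbers which contains $2$ and the primes ramified in $E/\Q$, and such that $V$ has a lattice which is self-dual outside $S$. We say that $K$, or $\Gamma=\SU(V)(F)\cap K$, has \emph{level in $S$} if $K=K_SK^S$, where $K^S$ is the stabilizer of such a lattice. The group $K_S$ is arbitrary. Every congruence subgroup has level in some $S$. Let $h_E$ be the class number of $E$, let $q_v$ be the norm of a place $v$ of $F$, and put
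\[
M=(5n^2)!\cdot h_E\cdot\prod_{v\mid S}|\GL_n(\F_{q_v^2})|.
\]

\begin{stmt}{Theorem A}
Let $n\ge5$. For every $\Gamma$ of level in $S$, the $\Z[1/M]$-module $H_1(\Gamma,\Z[1/M])$ is free.
\end{stmt}

So only the prime divisors of $M$ occur in the torsion of the whole infinite tower of levels in $S$.

\begin{stmt}{Corollary B}
Let $n\ge5$, let $K$ be neat of level in $S$, and let $\ell\nmid M$. Then
\[
\dim H^1(X_K(\C),\F_\ell)=\sum_{(\mu,t,\chi)}\dim\omega_V(\mu,t,\chi)^K,
\]
where the $\omega_V(\mu,t,\chi)$ are the Weil representations of (1.3). The N\'eron--Severi group of $X_{K,\C}$ has no $\ell$-torsion. Every abelian \'etale covering of degree prime to $M$ of a component of $X_{K,\C}$ is pulled back from an isogeny onto its Albanese variety.
\end{stmt}

The geometric input is the description of the supersingular locus by Vollaard and Wedhorn \cite{VW}. Its closed Bruhat--Tits strata of dimension one are Fermat curves of degree $p+1$. We show in Section~2 that a class in $H^1(X_K,\overline{\F}_\ell)$ is determined by its restrictions to these curves. This determines the Galois action on the class, and it converts the class into an automorphic form mod $\ell$ on a definite unitary group. The main step is then the following result (Theorem~4.6).

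\begin{stmt}{Theorem C}
Let $f$ be an automorphic form mod $\ell$ of banal level on a definite unitary group in $n\ge3$ variables. Suppose that $f$ generates a Weil representation at one suitable split place, and that along binary subspaces it satisfies the Hecke relations (1.4) of theta series. Then $f$ is the reduction of a theta series.
\end{stmt}

For binary spaces, a statement of this kind follows from the multiplicity one theorem of Diamond and Fujiwara. It describes the periods of $f$ over the diagonal torus when two of the $n$ characters vary. To combine these descriptions we must divide by periods of unary theta series, and we use Ratner's theorem to show that almost all of these have the same $\ell$-adic valuation.

Bergeron and Venkatesh \cite{BV} predict little torsion for lattices such as $\Gamma$, in contrast with lattices in $\SL_2(\C)$. Yasaki \cite{Ya} computed the integral cohomology of some noncompact Picard modular surfaces. The theorems of Boyer \cite{Boy} and of Caraiani and Scholze \cite{CS} give vanishing outside the middle degree at generic maximal ideals of the Hecke algebra. They do not apply to the ideals of theta series, which are the ones studied here.

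Several ideas are borrowed. The use of the Hodge index theorem on coverings goes back to Nori \cite{No}, and the averaging of special cycles in (3.1) to Venkataramana \cite{Ve}. The proof of Lemma~4.3 follows Sinnott \cite{Si}, Vatsal \cite{Va}, and Cornut and Vatsal \cite{CV}. Proposition~4.4 is a form of the nonvanishing mod $\ell$ of anticyclotomic Hecke $L$-values, for which see Finis \cite{Fi}, Hida \cite{Hi}, and Burungale, He, Kobayashi and Ota \cite{BHKO}. The last paper also works with CM forms on definite quaternion algebras.

We do not determine the torsion at the primes dividing $M$, and we do not treat $n=3,4$. The hypothesis $n\ge5$ is needed for the congruence subgroup property in (2.3).

Section~1 collects notation and facts on theta series. Sections~2 and~3 restrict cohomology classes to the supersingular locus and to Shimura curves. Theorem~C is proved in Section~4 and Theorem~A in Section~5.

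\section{Unitary groups and theta series}

\seg{1.1}{Hermitian spaces}
Let $\A$ be the ring of finite adeles of $F$, and let $\eta$ be the quadratic character of $E/F$. For a hermitian space $U$ we write $G_U$ for its unitary group and $G_U^1$ for the special unitary group. The centre of $G_U$ is the norm one torus $E^1$. Put $T=E^1(F)\backslash E^1(\A)$. A character of $T$ is \emph{unramified} at $v$ if it is trivial on the maximal compact subgroup of $E^1(F_v)$. At a split place $v=w\bar w$ we use $w$ to identify $G_U(F_v)$ with $\GL_m(F_v)$, where $m=\dim U$.

By Landherr's theorem $V\cong\langle a,1,\dots,1\rangle$. After conjugating $K$ we may assume that $K^S$ is the stabilizer of a diagonal lattice. Let $V_j$ be the sum of the first $j$ lines.

\seg{1.2}{Coefficients}
Fix a prime $\ell\nmid M$ and an isomorphism $\C\cong\Ql$, and put $k=\overline{\F}_\ell$. Then $\ell>5n^2$ and $\ell$ is unramified in $E$. Let $\varepsilon$ be the cyclotomic character mod $\ell$.

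A finite place $v$ of $F$ is \emph{banal} if $\ell\nmid|\GL_n(\F_{q_v^2})|$. Compact subgroups of $\GL_n(E\otimes F_v)$ then have pro-order prime to $\ell$, so we can average over them. The places above $S$ are banal. So is every $v$ for which $q_v$ is a primitive root mod $\ell$. Since $\ell\nmid h_E$, a character of $T$ which is ramified only at banal places has order prime to $\ell$. We identify it with its reduction.

\seg{1.3}{Weil representations}
Throughout, $\mu$ denotes a unitary Hecke character of $E$ which restricts to $\eta$ and whose infinite components are $(z/|z|)^{\pm1}$. Let $t\in E^\times$ be purely imaginary, taken modulo norms. The skew-hermitian line $\langle t\rangle$, the splitting character $\mu$ and the standard additive character define a Weil representation $\omega_U(\mu,t)$ of $G_U(\A)$. We always assume that the signs of $t$ are such that, for positive definite $U$, the Gaussian is fixed by the real unitary groups. Let $\omega_U(\mu,t,\chi)$ be the largest quotient on which the centre acts by the character $\chi$ of $T$. We use the following facts.

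\begin{enumerate}
\item[(W1)] For definite $U$, the theta series with the Gaussian at infinity is a $G_U(F)$-invariant functional $\theta$ on $\omega_U(\mu,t)$. For an orthogonal sum, both $\omega$ and $\theta$ are the tensor products of those of the summands.
\item[(W2)] At a split place, $\omega$ is the Schwartz space $\Sc(F_v^m)$, with
\[
(g\phi)(y)=\mu_w(\det g)\,|\det g|^{-1/2}\,\phi(g^{-1}y).
\]
At an inert place outside $S$ where $\mu$ is unramified, the stabilizer of a self-dual lattice fixes a nonzero vector if and only if $t$ has even valuation.
\item[(W3)] If $U$ is a line and $v$ is not split, every character of $E^1(F_v)$ occurs exactly once in the sum of the local Weil representations for the two classes of $t$ \cite{HKS}.
\item[(W4)] Let $U$ be definite of dimension $2$. If $\omega_U(\mu,t,\gamma)\ne0$, then $\theta$ embeds it in the space of automorphic forms. As $t$ varies, the images span the forms with trivial infinite component and central character $\gamma$ whose base change contains $\mu$ (\cite{Ha}, \cite{Liu}, Appendices B and D).
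\item[(W5)] For $n\ge3$ one has $H^1(X_K(\C),\C)\cong\bigoplus_{(\mu,t,\chi)}\omega_V(\mu,t,\chi)^K$ (\cite{Liu}, Proposition~4.13).
\end{enumerate}

\seg{1.4}{The operators $\tv_v$}
Let $U$ be binary and let $\mu$ be unramified outside $S$. Let $v$ be a place outside $S$ and $\ell$, with uniformizer $\varpi$, and fix a self-dual lattice in $U_v$.

If $v$ is split, the centre of the Iwahori--Hecke algebra of $\GL_2(F_v)$ is the ring of symmetric Laurent polynomials in the Satake parameters $x_1,x_2$. Put
\[
\tv_v=(x_1-\mu_w(\varpi))(x_2-\mu_w(\varpi)).
\]
On spherical vectors this is a spherical Hecke operator.

If $v$ is inert, let $K_0\subset G_U^1(F_v)\cong\SL_2(F_v)$ be the stabilizer of the lattice, and let $K_1$ be the stabilizer of a neighbouring vertex of the tree. On $K_0$-fixed vectors put
\[
\tv_v=\sum_{g\in K_1/(K_0\cap K_1)}g.
\]

\seg{1.5}{Binary spaces and quaternion algebras}
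\vspace{-\baselineskip}
\begin{stmt}{Lemma 1.1}
Let $\gamma$ be a character of $T$ which is ramified only at banal places. Then $\gamma$ extends to a Hecke character $\gamma_E$ of $E$, of finite order prime to $\ell$, which is ramified only at banal places. The new places of ramification can be chosen outside any given finite set.
\end{stmt}

\begin{proof}
It suffices to find an ideal $\mm$, supported at such places, with the following property: $\gamma(a)=1$ whenever $a=\alpha u\in E^1(\A)$, where $\alpha\in E^\times$ and $u$ is a unit idele with $u\equiv1\bmod\mm$.

For such an $a$, the element $\alpha\bar\alpha$ is a unit of $F$ congruent to $1$ mod $\mm$. By Chevalley's theorem \cite{Ch} we can choose $\mm$ so that it must be of the form $e^{2^N}$, for any prescribed $N$. The Kummer extensions in Chevalley's proof are unramified at $\ell$. So the auxiliary primes may be taken to have norm a primitive root mod $\ell$. Now $\alpha e^{-2^{N-1}}\in E^1(F)$. If $N$ and $\mm$ are large, $e^{2^{N-1}}u$ is close to $1$ wherever $\gamma$ is ramified. Hence $\gamma(a)=1$.
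\end{proof}

For binary $U$ we have $\GU(U)=(B^\times\times E^\times)/F^\times$ for a quaternion algebra $B$ over $F$. Suppose that $U$ is definite, and let $f$ be a function on $G_U(F)\backslash G_U(\A)$ with central character $\gamma$. By the Hasse norm theorem, $f$ extends uniquely to a left $\GU(U)(F)$-invariant function on the open subgroup $\GU(U)(F)\,\A_E^\times\,G_U(\A)$ with central character $\gamma_E$. Extend it by zero, and let $f_B$ be the restriction to $B^\times(\A)$. Then $f_B$ and $\gamma_E$ determine $f$.

At an unramified inert place, $\tv_vf=0$ means $T_vf_B=0$. At an unramified split place, the Satake parameters of $f_B$ are those of $f$ multiplied by $\gamma_{E,\bar w}(\varpi)$. Therefore:
\begin{equation}\tag{1.5.1}
\parbox{0.8\textwidth}{$\tv_vf=0$ for almost all $v$ if and only if $f_B$ has, for almost all $v$, the Hecke eigenvalues of the CM form attached to $\xi=\mu\gamma_E^c$.}
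\end{equation}

\section{Restriction to the supersingular locus}

In Sections 2, 3 and 5 we assume that $n\ge5$ and that $K$ is neat of level in $S$. Cohomology means geometric \'etale cohomology, with coefficients in $k$ unless others are indicated.

\seg{2.1}{The Bruhat--Tits strata}
Let $\pp$ be a place of $F$ which is inert in $E$, with $F_\pp=\Q_p$ and $p\notin S\cup\{\ell\}$. Let $W$ be the positive definite hermitian space which is isomorphic to $V$ at all finite places except $\pp$.

The variety $X_K$ has a smooth projective canonical model at $\pp$ \cite{Ki}. Over the maximal unramified extension it is open and closed in the PEL model of \cite{RSZ}. Let $\bar X$ be its geometric special fibre, so that $H^1(X_K)=H^1(\bar X)$. The supersingular locus of $\bar X$ is
\[
G_W(F)\backslash\bigl(\Nc\times G_W(\A^\pp)/K^\pp\bigr),
\]
compatibly with the Hecke operators away from $p$ (see \cite{LZ}, \S13.1). Here $\Nc$ is the scheme $\Nc_{0,\mathrm{red}}$ of \cite{VW}.

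By \cite{VW}, Theorems A, B and D, the scheme $\Nc$ is a union of smooth projective Deligne--Lusztig varieties $\Nc_\Lambda$. They are indexed by the vertex lattices $\Lambda\subset W_\pp$, and $\Nc_\Lambda$ has dimension $d$ if $\Lambda^\vee/\Lambda$ has length $2d+1$. A nonempty intersection of two of them is again one of them. The order complex of their inclusions is the building of $G_W^1(F_\pp)$. Those of dimension $1$ are Fermat curves of degree $p+1$, and each contains $p^3+1$ superspecial points.

Let $\Nc^{\le1}$ be the union of the Fermat curves, and let $\mathcal{C}\subset\bar X$ be the closed subscheme that it uniformizes. Then $\mathcal{C}$ is the union of the Ekedahl--Oort strata of dimension at most $1$ (\cite{VW}, \cite{BW}).

\seg{2.2}{Coverings of the strata}
\vspace{-\baselineskip}
\begin{stmt}{Lemma 2.1}
A finite \'etale covering of $\Nc$ which is trivial on every Fermat curve is trivial on $\Nc^{\le1}$.
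\end{stmt}

\begin{proof}
We first show that the covering is trivial on each $\Nc_\Lambda$ of dimension $2$. Up to a universal homeomorphism, $\Nc_\Lambda$ is the smooth surface $Y$ of planes $P\subset P^\perp$ in a hermitian space of dimension $5$ over $\F_{p^2}$. The Fermat curves are $C_x=\{P\supset x\}$, where $x$ is a rational isotropic line.

The tangent space of $Y$ at $P$ is $\Hom(P,P^\perp/P)$, so the normal bundle of $C_x$ is $P^\perp/P$. On the plane curve $C_x\subset\mathbb{P}(x^\perp/x)$ we have $P/x=\mathcal{O}(-1)$ and $\det(P^\perp/x)=\mathcal{O}(-p)$. Hence $C_x^2=(1-p)(p+1)$.

Let $D$ be the sum of the $p^2+1$ curves $C_x$ through one rational point of $Y$. Then $D\cdot C_x\ge1$ for each of them, so $D^2>0$. These curves meet only in that point, so the covering is trivial on $D$. A connected component of degree greater than one would thus contain two disjoint divisors of positive square. This contradicts the Hodge index theorem.

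It follows that the covering of $\Nc^{\le1}$ comes from a covering of the subcomplex of the building spanned by the vertices with $d\le2$. The building is obtained from this subcomplex by attaching cones, in the order of increasing $d$, over spherical buildings of dimension $d-1\ge2$. These are simply connected, and so is the building. Hence the subcomplex is simply connected.
\end{proof}

\seg{2.3}{Restriction to the Fermat curves}
Fix $\Lambda$ with $d=1$. Its stabilizer $K_\Lambda\subset G_W(F_\pp)$ acts on $\Nc_\Lambda$ through $\mathrm{U}_3(\F_p)$. Let $\tau$ be the dual of $H^1(\Nc_\Lambda)$. It is the reduction of the cuspidal unipotent representation, of dimension $p^2-p$.

For a definite space $U$, let $\Ac(U,R)$ be the module of locally constant $R$-valued functions on $G_U(F)\backslash G_U(\A)$. Pullback to the normalization of $\mathcal{C}$ is a map
\[
\iota\colon H^1(X_K)\longrightarrow\Hom_{K_\Lambda}\bigl(\tau,\Ac(W,k)^{K^\pp}\bigr).
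\]
It is defined for all levels away from $p$, and it is equivariant for the adelic group away from $p$.

\begin{stmt}{Proposition 2.2}
The map $\iota$ is injective. The geometric Frobenius of $E$ at $\pp$ acts on $H^1(X_K)$ by $-p$.
\end{stmt}

\begin{proof}
The Ekedahl--Oort strata outside $\mathcal{C}$ are smooth of dimension at least $2$, and they are affine \cite{Box}. By Artin vanishing and duality, $H^1_c(\bar X\setminus\mathcal{C})=0$. So $H^1(\bar X)\to H^1(\mathcal{C})$ is injective.

Let $\iota(c)=0$. By Lemma~2.1, the restriction of $c$ to a component $\Gamma'\backslash\Nc^{\le1}$ of $\mathcal{C}$ is given by a homomorphism $\Gamma'\to k$. Here $\Gamma'$ is a $\pp$-arithmetic congruence subgroup of $G_W^1(F)$. As $n\ge5$, the group $G_W^1$ has rank at least $2$ over $F_\pp$. Its congruence kernel is therefore trivial, by theorems of Rapinchuk, Tomanov, and Prasad and Rapinchuk (see \cite{PR}, \S\S4--5). So the profinite completion of $\Gamma'$ is the product of a group of order prime to $\ell$ and of hyperspecial subgroups, which are perfect. Hence $c=0$.

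Call a point of $X_K(\C)$ \emph{special} if it is attached to an $E$-rational negative line of $V$. The reciprocity law of a special point is $z\mapsto(z/\bar z)^{\pm1}$, which is trivial on the ideles of $F$. Thus, at every level,
\begin{equation}\tag{2.3.1}
\text{special points are fixed by $s^2$ for all } s\in\Gal_F\setminus\Gal_E.
\end{equation}
The special point given by $V_1$ has superspecial reduction. By weak approximation, the adelic group away from $p$ permutes the superspecial points of the tower transitively. So Frobenius fixes all of them, at all levels away from $p$.

Each component of the normalization of $\mathcal{C}$ is therefore defined over $\F_{p^2}$ and has at least $p^3+1$ rational points. Its genus is $p(p-1)/2$, so it attains the Weil bound. The Frobenius of its Jacobian is then $-p$.
\end{proof}

\seg{2.4}{The Galois action}
Let $\rho$ be the action of $\Gal_E$ on $H^1(X_K)$. Proposition~2.2 and the Chebotarev theorem give
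\begin{equation}\tag{2.4.1}
\rho(s^2)=-\varepsilon(s)^{-1}\qquad\text{for all } s\in\Gal_F\setminus\Gal_E.
\end{equation}

\begin{stmt}{Proposition 2.3}
The representation $\rho$ is a direct sum of characters. Each of them is the reduction of the $\ell$-adic character attached to $\mu|\cdot|^{-1/2}$, for some $\mu$ as in (1.3) which is unramified outside $S$.
\end{stmt}

\begin{proof}
Let $\sigma\in\Gal_E$. Applying (2.4.1) to $\sigma s$ and to $s$ gives $\rho(s\sigma s^{-1})=\varepsilon(\sigma)^{-1}\rho(\sigma)^{-1}$. The left side is multiplicative in $\sigma$, so the image of $\rho$ is abelian.

The representation is unramified outside $S$ and $\ell$. Above $S$ the image of inertia has order prime to $\ell$, by class field theory. Above $\ell$ the variety has good reduction, so $\rho$ comes from a Fontaine--Laffaille module with weights in $\{0,1\}$ \cite{Fa}.

Consider a generalized eigenspace of $\rho$. Its Fontaine--Laffaille module is a sum of pieces $D_j$, indexed by the embeddings of the residue field in $k$. Since all its constituents are isomorphic, $D_j$ has a single weight $a_j$. The divided Frobenius maps are therefore isomorphisms between the $D_j$, and the eigenspace is an unramified representation twisted by a character. So inertia above $\ell$ also has image of order prime to $\ell$. As $\ell\nmid h_E$, the same holds for the whole image, and $\rho$ is semisimple.

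The relation in the first paragraph shows that the weights $a_j$ at complex conjugate embeddings add up to $1$. So they define a CM type. Choose a character $\mu_0$ as in (1.3) of this type which is unramified outside $S$. Our character differs from the reduction of $\mu_0|\cdot|^{-1/2}$ by a character which is unramified outside $S$. By (2.4.1) the latter is trivial on the ideles of $F$. Multiply $\mu_0$ by its Teichm\"uller lift.
\end{proof}

We choose one $\mu$ for each character in $\rho$. Decomposing also under the centre, we obtain
\begin{equation}\tag{2.4.2}
H^1(X_K)=\bigoplus H(\mu,\chi).
\end{equation}

\section{Restriction to Shimura curves}

\seg{3.1}{Injectivity}
Let $X_j$ be the tower of Shimura varieties of $G_{V_j}$. We say that a class in $H^1$ of a member of this tower is of \emph{CM type} if (2.4.1) holds on it. This property passes to Hecke translates and to restrictions.

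There is an $s$ with $\varepsilon(s)\ne-1$, so a class of CM type which is fixed by all $s^2$ is zero. By (2.3.1), $s^2$ acts trivially on connected components. Hence it acts trivially on the kernel of the pullback to a deeper level. So a nonzero class of CM type stays nonzero in the tower.

\begin{stmt}{Proposition 3.1}
Let $u$ be a split place, and let $c$ be a class of CM type on $X_n$. If $gc$ restricts to zero on $X_2$ for all $g\in G_V^1(F_u)$, then $c=0$.
\end{stmt}

\begin{proof}
By induction it suffices to treat the restriction from $X_j$ to $X_{j-1}$, for $j\ge3$.

The representation of $G^1_{V_j}(F_u)$ on $H^2(X_j,\C)$ is semisimple. By Matsushima's formula and strong approximation, its invariants are the classes which are a multiple of the K\"ahler class on each component. The divisor $X_{j-1}$ meets every component, so its projection to the invariants is ample. Hence, at some finite level, there is an ample $\mathbb{R}$-divisor $D$ supported on a finite union $Z$ of translates of $X_{j-1}$.

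If a nontrivial $\Z/\ell$-covering of a component of $X_j$ were trivial on $Z$, it would contain disjoint copies of $D$. This contradicts the Hodge index theorem. So $H^1(X_j)\to H^1(Z)$ is injective.

Let $\tilde Z\to Z$ be the disjoint union of the translates. By descent, the kernel of $H^1(Z)\to H^1(\tilde Z)$ is a subquotient of $H^0(\tilde Z\times_Z\tilde Z)$. A nonempty intersection of rational subballs contains a rational line. So every component of $\tilde Z\times_Z\tilde Z$ contains a pair of special points, and $s^2$ acts trivially on the kernel. Since $c$ is of CM type, $c|_Z=0$.
\end{proof}

\seg{3.2}{Hecke relations}
Take $U=V_2$ in (1.4). Any two self-dual binary summands of the lattice at $v$ are conjugate under $K_v$, so the following result holds for all of them.

\begin{stmt}{Proposition 3.2}
Let $v$ be a place outside $S$ and $\ell$. Then $\tv_v$ kills $H(\mu,\chi)$. If $v$ is split and banal, then $\tv_v$ kills every vector in the $\GL_n(F_v)$-span of $H(\mu,\chi)$ which is fixed by the Iwahori subgroup of $\GL_2(F_v)$.
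\end{stmt}

\begin{proof}
Apply Proposition~3.1 with a banal split place $u\neq v$. The operator $\tv_v$ commutes with $G_V^1(F_u)$ and with restriction. So it suffices to prove $\tv_vc=0$ for a class $c$ on the curve $X_2$, of the given level at $v$, on which $\Gal_E$ acts by $\mu|\cdot|^{-1/2}$.

Let $v$ be split. By Carayol's theorem (\cite{Ca}, \cite{Liu}, Appendix~D), the Weil group at $w$ acts on the $\pi$-part of $H^1(X_2,\Ql)$ through a subrepresentation of the parameter of $\pi_v\otimes|\det|^{-1/2}$. (The opposite normalization of the Shimura datum gives $\pi_v^\vee$. In that case we replace $\mu$ by $\mu^c$ in (2.4.2).) A lift $\Phi$ of the geometric Frobenius therefore satisfies
\[
(\Phi-q_v^{1/2}x_1)(\Phi-q_v^{1/2}x_2)=0
\]
at Iwahori level and at hyperspecial level. The cohomology of a curve is torsion free, so this also holds over $k$. On $c$ it says that $\tv_vc=0$.

Let $v$ be inert. We may assume that $c$ has a central character $\gamma$. Choose $\gamma_E$ unramified at $v$, and work with levels which are hyperspecial at $v$. The construction of (1.5) extends $c$ to the Shimura curve of $\GU(V_2)$. This curve is covered, over $E$, by the product of the Shimura curve of $B^\times$ and a Shimura variety of the torus $E^\times$. The pullback of our class is $c_B\otimes\gamma_E$. So $\Gal_E$ acts on $c_B$ by a character $\xi$, which differs from $\mu|\cdot|^{-1/2}$ by a character unramified at $\ell$. In particular $\xi\ne\xi^c$.

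The curve of $B^\times$ is defined over $F$. Let $s\in\Gal_F$ be a Frobenius element at $v$. The Eichler--Shimura relation gives
\[
s\,T_vc_B=(s^2+q_vS_v)\,c_B,
\]
where $S_v$ is the central Hecke operator. The left side lies in the $\xi^c$-eigenspace of $\Gal_E$, and the right side lies in the $\xi$-eigenspace. So $T_vc_B=0$, that is, $\tv_vc=0$.
\end{proof}

\seg{3.3}{An auxiliary split place}
Fix $(\mu,\chi)$. Choose a split place $\rr$ with $F_\rr=\Q_r$, where $r>n$ lies outside $S$ and outside any given finite set, such that $r$ is a primitive root mod $\ell$ and
\begin{equation}\tag{3.3.1}
\bigl(\chi_\rr(r)\mu_w(r)^{-n}\bigr)^2\ne r^j\quad\text{in $k$, for } |j|\le n.
\end{equation}
This is possible by the Chebotarev theorem. Indeed, consider the norm one units at a place above $\ell$ of residue degree $e$. On them $\varepsilon$ and $\chi$ are trivial. The reduction of $\mu|\cdot|^{-1/2}$ is the power with exponent $\sum_{i<e}\pm\ell^i$ on a cyclic group of order $\ell^e\mp1$, so it has order at least $\ell-1$. Hence the character on the left of (3.3.1) takes at least $(\ell-1)/2n>2n+1$ values on each coset of $\ker\varepsilon$.

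Let $\omega_\chi$ be the largest quotient of $\Sc(\Q_r^n,k)$ with central character $\chi_\rr$, for the action (W2).

\begin{stmt}{Proposition 3.3}
The representation $\omega_\chi$ is irreducible. The $\GL_n(\Q_r)$-span $\Pi$ of $H(\mu,\chi)$ is a direct sum of copies of $\omega_\chi$.
\end{stmt}

\begin{proof}
As $\rr$ is banal, the usual theory of the Iwahori block applies \cite{Vi}. So $\Pi$ has finite length, all its constituents have Iwahori fixed vectors, and these vectors map isomorphically to the Jacquet module $\Pi_N$ for the upper triangular Borel subgroup.

Let $y_i$ be the action on the unnormalized module $\Pi_N$ of the diagonal matrix with $r$ in position $i$ and $1$ elsewhere. Put $a=\mu_w(r)r^{-1/2}$ and $b=\mu_w(r)r^{1/2}$. Proposition~3.2, applied to the blocks $\GL_2$ on the diagonal, gives
\begin{equation}\tag{3.3.2}
(y_i-a)(y_{i+1}-b)=0\qquad(1\le i<n).
\end{equation}
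Since $a\ne b$, every exponent of $\Pi$ has the form $e_j=(a,\dots,a,*,b,\dots,b)$, with $*$ in position $j$. The central character determines $*$, and $*\ne a,b$ by (3.3.1).

The $e_j$ belong to one regular principal series. Consecutive ones differ by a simple reflection whose intertwining operator is invertible, again by (3.3.1). So there is a unique irreducible representation having some $e_j$ as an exponent, and it has all of them. The exponents of $\omega_\chi$ are exactly $e_1,\dots,e_n$. Thus $\omega_\chi$ is irreducible, and it is the only constituent of $\Pi$.

On the generalized eigenspace of $e_1$, all $y_i-a$ are invertible. By (3.3.2), $y_2,\dots,y_n$ act on it by scalars, and then so does $y_1$. By Frobenius reciprocity, $\dim\Hom(\Pi,\omega_\chi)$ equals the length of $\Pi$.
\end{proof}

\section{Toric expansions on definite unitary groups}

Let $W=W_1\oplus\dots\oplus W_n$ be an orthogonal sum of positive definite lines, with $n\ge3$. Let $\Sigma=\Sigma_0\sqcup\{\rr\}$ be a finite set of banal places, where $\Sigma_0$ contains the places above $S$, and where $\rr$ is split with $F_\rr=\Q_r$ and $r>n$. We assume that each $W_i$ has a lattice which is self-dual outside $\Sigma_0$. For any sum $U$ of such lines, $K^\Sigma$ denotes the stabilizer outside $\Sigma$ of the sum of these lattices. We fix $\mu$ unramified outside $S$.

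\seg{4.1}{Families and their periods}
Let $T_1$ be the quotient of $T$ by the maximal compact subgroups at all places other than $\rr$. Then $T_1\cong\Delta\times\Z_r$ with $\Delta$ finite. We note that
\begin{equation}\tag{4.1.1}
\text{an idele $a$ with $a_\rr=1$ and with image in $\Delta$ is a unit everywhere.}
\end{equation}
Indeed, some power of $a$ equals $\alpha u$, with $\alpha\in E^1(F)$ and $u$ a unit idele with $u_\rr=1$. Comparing components at $\rr$ gives $\alpha=1$.

By a \emph{coset} we mean a coset of $\hat T_1$ in the group of characters of $T$ unramified outside $\Sigma$. The members of a coset agree on the maximal compact subgroups at $\Sigma_0$. Almost all of them are ramified at $\rr$.

Let $U$ be a sum of $m$ of our lines, with repetitions allowed, and let $R$ be $k$, $\Zl$ or $\Ql$. A \emph{family} on $U$ is a $\GL_m(\Q_r)$-equivariant map
\[
f\colon\Sc(\Q_r^m,R)\longrightarrow\Ac(U,R)
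\]
whose image has a central character and is fixed by $K^\Sigma$ and by an open subgroup at $\Sigma_0$. It has \emph{type} $(\Gc_1,\dots,\Gc_m)$ if the maximal compact subgroup of the diagonal torus at $\Sigma_0$ acts as prescribed by the cosets $\Gc_i$. Every family is a finite sum of families having a type.

The quotient of $\Sc(\Q_r^m,\Zl)$ by a central character is finitely generated under $\GL_m(\Q_r)$, and an automorphic form on $U$ takes finitely many values. So a nonzero family over $\Ql$ has a multiple which is integral with nonzero reduction. For the same reason, a family over $k$ is defined over a finite field.

At a split place $v\in\Sigma$ put
\[
Z_{v,\beta}(\phi)=L(\tfrac12,\beta_v/\mu_w)^{-1}\int_{F_v^\times}\phi(y)\,(\beta_v/\mu_w)(y)\,|y|^{1/2}\,d^\times y,
\]
where the units have volume one. If the restriction of $\beta$ to the units is fixed and $\phi$ is integral, this is an integral Laurent polynomial in $\beta(\varpi_v)$. Every such polynomial occurs. A \emph{polynomial} on a coset is a Laurent polynomial in the $\beta(\varpi_v)$, for the split places $v\in\Sigma_0$.

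For $\beta=(\beta_1,\dots,\beta_m)$, let $P_\beta$ be the integral against $\beta^{-1}$ over the diagonal torus $T^m$, of volume one. If all $\beta_i$ are ramified at $\rr$, then uniqueness of equivariant functionals on $\Sc(\Q_r)$ gives
\[
P_\beta(f(\phi))=a_f(\beta)\,Z_{\rr,\beta}(\phi)
\]
for a scalar $a_f(\beta)$. It vanishes unless $\beta_1\cdots\beta_m$ is the central character of $f$.

Finally we normalize the theta series. We consider only those $t$ which have even valuation at the inert places outside $\Sigma$. Outside $\Sigma$ we use the spherical vectors given by a lattice in $\langle t\rangle$. A coset $\Gc$ is \emph{$t$-admissible} for $W_i$ if its components at the nonsplit places of $\Sigma_0$ occur in $\omega_{W_i}(\mu,t)$. By (W3) this holds for at most one $t$. We then fix eigenvectors at these places. For $\beta\in\Gc$ we define $L_i(\beta)\in\Ql$ by
\[
P_\beta(\theta(\phi))=L_i(\beta)\prod_{v\in\Sigma\text{ split}}Z_{v,\beta}(\phi_v).
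\]
By (W1), the toric periods of theta series on sums of lines are products of such expressions.

\seg{4.2}{The expansion principle}
Let $\chi$ be a character of $T$ which is unramified outside $\Sigma_0$ and satisfies (3.3.1). We parametrize the $\beta$ with product $\chi$ by $(\beta_1,\dots,\beta_{n-1})$. A set of such $\beta$ is \emph{thin} if it lies in a finite union of sets of the form $\{\prod_{i\in J}\beta_i=z\}$, with $\emptyset\ne J\subset\{1,\dots,n-1\}$.

\begin{stmt}{Proposition 4.1}
Let $f$ be a family on $W$ over $k$, of a given type and with central character $\chi$. If $a_f$ vanishes outside a thin set, then $f=0$.
\end{stmt}

\begin{proof}
Let $\psi$ be a $k$-valued character of $\Q_r$ with kernel $\Z_r$. Let $\phi_0(y)=\psi(r^{-2}y_2)$ for $y\in e_1+r\Z_r^n$, and $\phi_0(y)=0$ otherwise. Since $\chi$ is unramified at $\rr$, the image of $\phi_0$ in $\omega_\chi$ is nonzero.

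Put $x=(1,\dots,1)$ and $\lambda(y)=y_1+\dots+y_{n-1}-(n-1)y_n$. Let $\Omega$ be the nonempty open set of $g\in\SL_n(\Z_r)$ such that, mod $r$, we have $ge_1=x$ and $(g^{-1}y)_2=\lambda(y)$. Put $d=\diag(1,r,1,\dots,1)$.

Let $g\in\Omega$ and $j\ge1$. For nonempty $J\subset\{1,\dots,n-1\}$, let $u_J$ be the diagonal matrix with entries $1+r^{j+1}$ on $J$ and $1$ elsewhere. Then $u_J$ multiplies $gd^j\phi_0$ by $\psi(-|J|/r)\ne1$. If $j$ is large, each $\beta$ in the thin set is trivial on some $u_J$. So all periods $P_\beta$ of $f(gd^j\phi_0)$ vanish, and this function is zero on $T^n$.

Fix $a\in T^n$. The function $g\mapsto f(\phi_0)(ag)$ is locally constant on a compact quotient of $\SL_n(\Q_r)$. It vanishes on $\Omega\,(d^n/r)^j$ for all large $j$. By the Howe--Moore mixing theorem, these sets eventually meet any given nonempty open set. So the function is zero. By strong approximation $f(\phi_0)=0$. As $\omega_\chi$ is irreducible, $f=0$.
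\end{proof}

\seg{4.3}{Nonvanishing of periods}
Write $n(x)$ and $n^-(x)$ for the upper and lower unipotent matrices in $\SL_2(\Q_r)$.

\begin{stmt}{Lemma 4.2}
Let $\Gamma_1,\dots,\Gamma_h$ be pairwise noncommensurable cocompact lattices in $\SL_2(\Q_r)$. Let $O\subset\prod\Gamma_i\backslash\SL_2(\Q_r)$ and $\kappa\subset\Q_r$ be nonempty open sets. For all large $j$ there is a $y\in\kappa$ such that the diagonal image of $n(y)\diag(r^j,r^{-j})$ lies in $O$.
\end{stmt}

\begin{proof}
The elements which conjugate one $\Gamma_i$ into the commensurability class of another form a countable set, and this set does not contain $1$. So we can choose $y_0\in\kappa$ such that none of them lies in $n(y_0)n^-(\Q_r)n(-y_0)$.

By Ratner's theorem (\cite{CV}, \S\S2.6--2.7), the diagonal images of $n(y_0)n^-(r^{-j}u)$ then become uniformly distributed as $j\to\infty$. Here $u$ ranges over any fixed compact open neighbourhood of $1$. Now use the identity
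\[
n(y_0+r^j/u)\diag(r^j,r^{-j})=n(y_0)\,n^-(r^{-j}u)\,n(-r^j/u)\begin{pmatrix}0&1\\-1&0\end{pmatrix}\diag(u,u^{-1}).
\]
\end{proof}

\begin{stmt}{Lemma 4.3}
Let $f\neq0$ be a family over $k$ on a binary space $U$, of type $(\Gc,\Gc')$, whose central character $\gamma$ is ramified at $\rr$. Then $a_f(\beta,\gamma/\beta)\ne0$ for all but finitely many $\beta\in\Gc$.
\end{stmt}

\begin{proof}
The image of $f$ is an irreducible principal series. Suppose that $a_f(\beta,\gamma/\beta)=0$ for infinitely many $\beta$. We may assume that these have the form $\beta_0b$, where $\beta_0$ is fixed and $b$ is a character of $T_1/\Delta\cong\Z_r$. We regard $T$ as the first factor of the diagonal torus.

Choose a finite field $\F_Q$ over which $f$ and $\beta_0$ are defined, with $Q\equiv1\bmod r$. Let $r^e$ be the exact power of $r$ dividing $Q-1$. The period also vanishes for all Galois conjugates of $\beta$ over $\F_Q$. These are the $\beta h$, where $h$ is a power of $b^{r^e}$.

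Let $r^m$ be the conductor of $\beta$ at $\rr$, with $m$ large. Summing over $h$, we find that $f(\phi)\beta^{-1}$ has integral zero over each coset of $\Delta\cdot(1+r^{m-e}\Z_r)$ in $T_1$.

The function $x\mapsto\beta_\rr(1+r^mx)$ is a nontrivial character $\psi_0$ of $r^{-e}\Z_r/\Z_r$. Passing to a subsequence, we may assume that $\psi_0$ and the parity of $m$ are constant. By the Kirillov model there is a $\phi_0$ such that $f(\phi_1)\ne0$, where
\[
\phi_1=\int_{r^{-e}\Z_r}\psi_0(-x)\,n(x)\phi_0\,dx.
\]
Put $d_m=\diag(r^m,1)$ and take $\phi=n(1)d_m\phi_0$. For $u=1+r^mx$ we have
\[
\diag(u,1)\,n(1)\,d_m=n(1)\,d_m\,n(x)\diag(u,1).
\]
For large $m$ the last factor fixes $\phi_0$. So for every idele $a\in E^1(\A)$,
\[
\sum_{\delta\in\Delta}\beta_0(\delta)^{-1}f(\phi_1)\bigl(a\delta\,n(1)d_m\bigr)=0,
\]
where the $\delta$ are fixed ideles representing $\Delta$. Multiplying $a$ by an element $y\in\Z_r^\times$ close to $1$, we may replace $n(1)$ by $n(y)$.

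Consider the stabilizers in $\SL_2(\Q_r)$ of the points $a\delta$. If two of them are commensurable, then $\delta_\rr/\delta'_\rr\in E^1(F)$, because the commensurator of an arithmetic lattice is the group of rational points of the adjoint group. By (4.1.1) this forces $\delta=\delta'$.

By Lemma~4.2, the terms of the sum can therefore be moved independently in their $\SL_2(\Q_r)$-orbits. So $f(\phi_1)$ is constant on each of these orbits. As $a$ varies, they exhaust the domain of $f(\phi_1)$, by strong approximation. This is impossible, since $f(\phi_1)$ is a nonzero eigenvector for $\psi_0\ne1$.
\end{proof}

\begin{stmt}{Proposition 4.4}
Let $\Gc$ be $t$-admissible for $W_i$. There is an $L_i^0\in\Ql^\times$ such that $L_i(\beta)/L_i^0$ is an $\ell$-adic unit for all but finitely many $\beta\in\Gc$.
\end{stmt}

\begin{proof}
Let $\nu(\beta)\in\Q\cup\{\infty\}$ be the valuation of $L_i(\beta)$. At each split $v\in\Sigma_0$ choose an eigenvector of the units with $Z_{v,\beta}=1$. For $\gamma\in\Gc\cdot\Gc$ ramified at $\rr$, let $f_\gamma$ be the $\gamma$-component of the resulting theta series on $W_i\oplus W_i$. This is a family, and it is nonzero by (W4).

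Let $\kappa_\gamma$ be the least valuation of its values on integral Schwartz functions. Since $a_{f_\gamma}(\beta,\gamma/\beta)=L_i(\beta)L_i(\gamma/\beta)$, we have
\begin{equation}\tag{4.3.1}
\nu(\beta)+\nu(\gamma/\beta)\ge\kappa_\gamma
\end{equation}
whenever both characters are ramified at $\rr$. For fixed $\gamma$, equality holds for almost all $\beta$, by Lemma~4.3.

Let $\gamma'=\gamma h$ be a second such character. Then $\nu(\beta h)-\nu(\beta)=\kappa_{\gamma'}-\kappa_\gamma$ for almost all $\beta$. As $h$ has finite order, $\kappa_\gamma=\kappa$ is independent of $\gamma$.

Taking $\gamma=\beta^2$ in (4.3.1) now gives $\nu(\beta)\ge\kappa/2$ for almost all $\beta$. The equality for one fixed $\gamma$ then gives $\nu(\beta)=\kappa/2$ for almost all $\beta$.
\end{proof}

We write $\bar L_i(\beta)\in k^\times$ for the reduction of $L_i(\beta)/L_i^0$, when this is a unit.

\seg{4.4}{Binary spaces}
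We use the Taylor--Wiles method in the form due to Diamond and Fujiwara (\cite{Di}, \cite{Fu}; see also \cite{Ge}, \S5). Recall that $\ell>5$ is unramified in $F$.

Let $B$ be a totally definite quaternion algebra over $F$. Consider the forms of weight $2$ on $B^\times$, with coefficients in a sufficiently large $\ell$-adic ring of integers. Fix a central character of order prime to $\ell$, and a level which is hyperspecial outside a finite set $\Sigma'$ of places prime to $\ell$. Let $\mm$ be a maximal ideal of the Hecke algebra, with Galois representation $\bar\rho$. Assume that
\begin{enumerate}
\item[(a)] $\bar\rho$ is irreducible over $F(\zeta_\ell)$;
\item[(b)] $H^0(F_v,\ad^0\bar\rho(1))=0$ for all $v\in\Sigma'$.
\end{enumerate}
\emph{Then the dual of the localization at $\mm$ is free over the universal ring of those deformations of $\bar\rho$ which have the given determinant, are flat above $\ell$, and are unramified outside $\Sigma'$ and $\ell$.} No condition on the level at $\Sigma'$ is needed. By (b) all the local deformation rings are formally smooth, so the patched module is a maximal Cohen--Macaulay module over a regular ring.

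\begin{stmt}{Proposition 4.5}
Let $U=W_i\oplus W_j$. Fix a type $(\Gc_i,\Gc_j)$ and a level at $\Sigma_0$. There are a finite set $\mathcal{Z}$ of characters and a finite-dimensional space $\Pc$ of polynomials on $\Gc_i$, spanned by monomials, with the following property.

Let $f\ne0$ be a family over $k$ on $U$, of this type and level and with central character $\gamma\notin\mathcal{Z}$, whose image is killed by almost all $\tv_v$. Then $\Gc_i$ and $\Gc_j$ are admissible for the same $t$, and there is a $P\in\Pc$ such that
\[
a_f(\beta,\gamma/\beta)=P(\beta)\,\bar L_i(\beta)\,\bar L_j(\gamma/\beta)\qquad\text{whenever }\beta,\gamma/\beta\notin\mathcal{Z}.
\]
\end{stmt}

\begin{proof}
Write $\gamma=\gamma_0b^2$, where $\gamma_0$ lies in a finite set and $b$ is a character of $T_1/\Delta$. Extend $\gamma_0$ by Lemma~1.1, and extend $b^2$ by $z\mapsto b(z/\bar z)$. Then all the $\gamma_E$ are unramified outside a fixed finite set $\Sigma'\supset\Sigma$ of banal places.

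By (1.5.1), each $f(\phi)_B$ is killed by the maximal ideal $\mm$ of $\bar\rho=\Ind\bar\xi$, where $\xi=\mu\gamma_E^c$. We have
\[
\ad^0\bar\rho=\eta\oplus\Ind(\xi/\xi^c),\qquad(\xi/\xi^c)(z)=\mu(z)^2\gamma(\bar z/z).
\]
The character $\xi/\xi^c$ has order greater than $2$ on inertia at $\ell$, and conjugation inverts it. So it is nontrivial over $E(\zeta_\ell)$, and (a) holds.

At a nonsplit $v\in\Sigma'$, condition (b) follows from $q_v^2\not\equiv1\bmod\ell$, because $\xi/\xi^c$ is trivial on $F_v^\times$. At $\rr$ it holds if $\gamma$ is ramified. At any other split $v\in\Sigma'$ it fails for only finitely many values of $b(\varpi_v)$. By (4.1.1), $\varpi_v$ has infinite order in $T_1$, so this excludes only finitely many $\gamma$.

For the remaining $\gamma$, the representation $\Ind\xi$ is a point of the deformation ring. By freeness, the $\mm$-torsion in the forms over $k$ has the same dimension as the eigenspace of the CM form in characteristic zero. So it is the reduction of that eigenspace. We restrict the lifts to $G_U$ and average over $K^\Sigma$. By (W4), each $f(\phi)$ is then the reduction of an integral form in
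\[
\bigoplus_t\theta\bigl(\omega_U(\mu,t,\gamma)^{K^\Sigma}\bigr).
\]

Take the eigenspace of the diagonal torus at the nonsplit places of $\Sigma_0$ that is prescribed by the type. It is nonzero, so $\Gc_i$ and $\Gc_j$ are admissible for one and the same $t$. This eigenspace is the tensor product, over the split $v\in\Sigma$, of the $\gamma$-quotients of $\Sc(F_v^2)$. By (b), these principal series have irreducible reduction.

A stable lattice in the eigenspace is therefore unique up to a scalar. So the integral forms in it are $c\,\theta(\text{integral Schwartz functions})$, for some $c\in\Ql^\times$. By Schur's lemma there is an integral Schwartz function $\phi'$ at the split places of $\Sigma_0$, of the given level, such that $f(\phi)$ is the reduction of the $\gamma$-component of $c\,\theta(\phi\otimes\phi')$ for all $\phi$.

Periods of integral forms are integral, so $cL_i^0L_j^0\in\Zl$. We obtain the stated formula, with $P$ a multiple of $\prod_vZ_{v,(\beta,\gamma/\beta)}(\phi')$. Finally, the Schwartz functions of a given level on $F_v^2$ form a finitely generated module over the centre. So only finitely many monomials occur in $P$, and they do not depend on $\gamma$.
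\end{proof}

\seg{4.5}{Arbitrary dimension}
\vspace{-\baselineskip}
\begin{stmt}{Theorem 4.6}
Let $f$ be a family over $k$ on $W$, with central character $\chi$ as in (4.2). Suppose that, for each $i<n$, its image is killed by almost all the operators $\tv_v$ of the binary space $W_i\oplus W_n$. Then $f$ is the reduction of an integral family with values in $\sum_t\theta\bigl(\omega_W(\mu,t,\chi)\bigr)$.
\end{stmt}

\begin{proof}
We may assume that $f\ne0$ has a type $(\Gc_1,\dots,\Gc_n)$. Fix $i<n$. For the indices other than $i$ and $n$, fix characters and Schwartz functions, and integrate over the corresponding factors of the torus. The result is a family on $W_i\oplus W_n$ to which Proposition~4.5 applies.

By Proposition~4.1, $a_f$ is not supported on a thin set. So all $\Gc_i$ are admissible for the same $t$. Moreover there is a finite set $\mathcal{Z}$ such that the function
\[
A(\beta_1,\dots,\beta_{n-1})=a_f(\beta)\Big/\prod_{i=1}^n\bar L_i(\beta_i)
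\]
is defined when no $\beta_i$ lies in $\mathcal{Z}$, and has the following property. Fix all the variables except $\beta_i$, in such a way that $\beta_i\beta_n\notin\mathcal{Z}$. Then $A$ is given by an element of a fixed space $\Pc_i$ of polynomials in $\beta_i$.

Choose finite sets $Y_i\subset\Gc_i$ such that the restriction $\Pc_i\to k^{Y_i}$ is bijective. Since $\Pc_i$ is spanned by monomials, we may translate $Y_i$ freely. So we can arrange that all points of $\prod Y_i$ satisfy the above conditions involving $\mathcal{Z}$. For $\beta$ outside a thin set, these conditions then hold at every point obtained from $\beta$ by replacing some of the $\beta_i$, $i<n$, by elements of $Y_i$.

Interpolating in one variable after another, we see that outside a thin set $A$ is given by an element of $\Pc_1\otimes\dots\otimes\Pc_{n-1}$. Lift this polynomial to $\Zl$. The lift equals $\prod_vZ_{v,\beta}(\phi')$ for some integral Schwartz function $\phi'$ of the given type at the split places of $\Sigma_0$.

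Let $\tilde f(\phi)$ be the $\chi$-component of $(L_1^0\cdots L_n^0)^{-1}\theta(\phi\otimes\phi')$. Outside a thin set, $a_{\tilde f}$ is integral and reduces to $a_f$. If $\tilde f$ were not integral, a suitable multiple of it would have a nonzero reduction whose coefficients vanish outside a thin set. This contradicts Proposition~4.1. So $\tilde f$ is integral, and the same proposition shows that it reduces to $f$.
\end{proof}

\section{The first homology}

\seg{5.1}{A local comparison}
Choose $\pp$ as in (2.1), with $p$ a primitive root mod $\ell$. Then $\pp$ is banal. We also write $\tau$ for the cuspidal unipotent representation in characteristic zero.

\begin{stmt}{Lemma 5.1}
If $\mu$ and $\chi$ are unramified at $\pp$, then
\[
\dim\Hom_{K_\Lambda}\bigl(\tau,\omega_W(\mu,t,\chi)_\pp\bigr)\le\dim\omega_V(\mu,t,\chi)_\pp^{K_\pp}.
\]
\end{stmt}

\begin{proof}
The reductive quotient of $K_\Lambda$ is $\mathrm{U}_3(\F_p)\times\mathrm{U}_{n-3}(\F_p)$. The generalized lattice model describes the vectors in $\omega_W(\mu,t)_\pp$ that are fixed by the pro-unipotent radical (\cite{MVW}, \cite{Pan}). Up to a character, they form the Weil representation of the first factor if $t$ has even valuation, and that of the second factor otherwise.

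In the second case $\tau$ does not occur. In the first case it occurs at most once. Indeed, the Weil representation of $\mathrm{U}_3(\F_p)$ is the sum of $p$ irreducible representations of dimension $p^2-p+1$ and one of dimension $p^2-p$. In this case the right side is nonzero by (W2).
\end{proof}

\seg{5.2}{Proof of Theorem A and Corollary B}
First let $K$ be neat. Fix a summand $H(\mu,\chi)$ in (2.4.2), and choose $\rr\nmid p$ as in (3.3). Let $\Sigma_0$ consist of $\pp$ and the places above $S$. As in (1.1) we may assume that $W=\langle a',1,\dots,1\rangle$, and that outside $\Sigma_0$ the group $K$ stabilizes a diagonal lattice of $W$.

By Proposition~3.3, $H(\mu,\chi)$ lies in a sum $\Pi$ of quotients of $\Sc(\Q_r^n,k)$. Composing the map $\Sc(\Q_r^n,k)\to\Pi$ onto one summand with $\iota$, and evaluating at a vector of $\tau$, we get a family on $W$. By Proposition~3.2 and the equivariance of $\iota$, it satisfies the hypothesis of Theorem~4.6. So the values of $\iota(H(\mu,\chi))$ are reductions of integral forms in $\sum_t\theta(\omega_W(\mu,t,\chi))^{K^\Sigma}$.

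The group $K_SK_\Lambda K_\rr$ has pro-order prime to $\ell$, so reduction preserves the multiplicities of its representations. The map $\iota$ is injective by Proposition~2.2. With Lemma~5.1 we obtain
\[
\dim H(\mu,\chi)\le\sum_t\dim\Hom_{K_\Lambda}\bigl(\tau,\omega_W(\mu,t,\chi)^{K^\pp}\bigr)\le\sum_t\dim\omega_V(\mu,t,\chi)^K.
\]
Summing over $(\mu,\chi)$ and using (W5) gives $\dim H^1(X_K,k)\le\dim H^1(X_K,\C)$. By the universal coefficient theorem, equality holds, and $H_1(X_K(\C),\Z)$ has no $\ell$-torsion.

An arbitrary $\Gamma$ of level in $S$ contains a normal subgroup of index prime to $\ell$ which belongs to a neat $K$ of level in $S$. By transfer, $H_1(\Gamma,\Z_\ell)$ is a direct summand of the first homology of this subgroup. This proves Theorem~A.

For a smooth projective complex variety, the torsion of $H_1$ is dual to the torsion of the N\'eron--Severi group. The quotient of $H_1$ by its torsion is the fundamental group of the Albanese variety. Corollary~B follows. \hfill$\Box$

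\end{document}
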